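# Embedded constant mean curvature 2-spheres of small mean curvature in Riemannian 3-spheres

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every Riemannian 3-sphere contains at least two embedded 2-spheres of constant mean curvature $H$, for every sufficiently small $H>0$. No curvature or genericity assumption is made. It follows that embedded existence can fail only for $H$ in a compact subinterval of $(0,\infty)$, where known examples show that it sometimes does. We also show that two is the optimal number among spheres of controlled area. The proof has three ingredients: foliations near stable minimal spheres, a finite-dimensional reduction around a possibly degenerate and non-isolated set of minimal spheres, and the symmetry that exchanges the two sides of a surface.

## 1. Introduction

This paper concerns embedded 2-spheres of prescribed constant mean curvature (CMC) in a 3-sphere with an arbitrary metric. For $H=0$, Simon and Smith [Sm] produced an embedded minimal sphere. For large $H$, Ye [Y] and Pacard–Xu [PX] obtained embedded CMC spheres by perturbing small geodesic spheres. For the remaining values, the general result is due to Cheng and Zhou [CZ]: a branched immersed CMC sphere exists for almost every $H>0$, and for every $H$ with $\mathrm{Ric}_g>-\frac{H^2}{2}g$. For an arbitrary metric, their theorem allows exceptional values to accumulate at $0$, and it gives no information on embeddedness. Our first result settles both points near $H=0$.

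**Theorem 1.1.** *For every smooth Riemannian metric $g$ on $S^3$ there is $H_0>0$ with the following property. For every $H\in(0,H_0)$, there are at least two distinct embedded 2-spheres in $(S^3,g)$ with constant mean curvature $H$, and one of them has Morse index at most one.*

Rosenberg and Smith [RS] conjectured that embedded CMC spheres exist for all $H$ when $g$ has positive sectional curvature. In this form the conjecture fails. In a Berger sphere with short fibers, the CMC sphere is unique up to congruence [AR], and it is not embedded for a range of $H$ [T]. Some values of $H$ must therefore be excluded. Together with [PX], Theorem 1.1 shows that a compact set of them is always enough.

**Corollary 1.2.** *For every metric $g$ on $S^3$ there is a compact interval $I\subset(0,\infty)$ such that, for every positive $H\notin I$, $(S^3,g)$ contains at least two embedded 2-spheres of constant mean curvature $H$.*

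Two is the number predicted by Zhou's twin bubble conjecture [Z], which does not restrict the topology. For small $H$ one might expect more. A bumpy metric has four embedded minimal spheres [WZ1], and the implicit function theorem turns these into eight CMC spheres. Our second result shows that degenerate metrics behave differently.

**Theorem 1.3.** *There are metrics on $S^3$, arbitrarily close to the unit round metric in $C^\infty$, which for every sufficiently small $H>0$ contain exactly two embedded 2-spheres with constant mean curvature $H$ and area at most $5\pi$.*

Theorem 1.1 is the case $M=S^3$, $h\equiv1$ of the following statement.

**Theorem 1.4.** *Let $(M,g)$ be a closed connected Riemannian 3-manifold with $H_2(M;\mathbb Z_2)=0$ and Heegaard genus $\mathfrak g$. Let $h$ be a smooth positive function on $M$. For every sufficiently small $H>0$, $M$ contains two distinct connected closed embedded surfaces of genus at most $\mathfrak g$ with mean curvature $Hh$. One of them has Morse index at most one.*

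**Remark 1.5.** These results are perturbative in $H$, though not in $g$, and $H_0$ is not explicit. They fall short of the natural corrected form of the Rosenberg–Smith conjecture, which asks for an Alexandrov embedded CMC sphere for every $H$ under positive curvature. We do not prove that statement.

### Related work

The min-max theory of Zhou and Zhu [ZZ] gives an almost embedded closed CMC hypersurface for every $H$, and Dey [D] showed that there are many when $H$ is small. Neither result prescribes the topology. Gaia and Li [GL] extended [CZ] to closed orientable 3-manifolds, obtaining branched immersed surfaces of genus at most the Heegaard genus for almost every $H$. For small $H$ and $\mathbb Z_2$-homology spheres, Theorem 1.4 removes the branch points, the self-intersections and the exceptional set from their theorem.

The results closest to ours use Simon–Smith theory for prescribed mean curvature, developed by Sarnataro–Stryker [SS] and Wang–Zhou [WZ1]. In general it produces $C^{1,1}$ surfaces that may touch themselves along minimal pieces. Smooth embedded spheres have been extracted from it in the round 3-sphere under a pinching condition on the prescribing function: one in [SS], and two by Mazurowski and Zhou [MZ]. For $H=0$ and an arbitrary metric, Wang and Zhou [WZ2] recently found two embedded minimal spheres. This does not imply Theorem 1.1, because a degenerate minimal sphere need not survive a perturbation of the equation.

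### Overview of proofs

Since $g$ is arbitrary, its minimal spheres may be degenerate and may form a complicated closed set. A degree count does not help either: in the round sphere the oriented equators form a copy of $S^3$, whose Euler characteristic is zero.

Suppose first that some minimal sphere is stable. We foliate a neighborhood by CMC spheres, as in [BBN] and [So]. If the leaves are minimal, we follow them as far as they go. Just beyond each end the mean curvature takes all small values, and this gives one solution on each side.

Otherwise we consider the compact set of least-area minimal spheres, each taken with both of its sides. We record finitely many moments of the enclosed domain and penalize their distance from a point $y\in\mathbb R^k$. This is a Moreau–Yosida regularization. It reduces the problem near the whole compact set to one smooth function of $y$, which is even when $H=0$.

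A theorem of Marques and Neves [MN] shows that this function has exactly one descending direction. After we maximize along that direction, the least-area spheres become a strict minimum set. A neighborhood of this set still traps the gradient flow when $H$ is small. If it contained only one critical point it would be contractible, which is impossible because $y\mapsto-y$ acts freely on it.

For Theorem 1.3 we use the Zoll metrics of Ambrozio, Marques and Neves [AMN]. In these metrics the CMC spheres near the equators correspond to critical points of the enclosed volume, and we arrange for that function to have only two.

### Organization

Section 2 collects the results we quote and derives a mountain pass inequality. Section 3 treats the stable case. Section 4 constructs the reduction, and Section 5 completes the proofs of Theorem 1.4 and Corollary 1.2. Theorem 1.3 is proved in Section 6.

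## 2. Preliminaries

In Sections 2–5, $M$, $g$, $h$ and $\mathfrak g$ are as in Theorem 1.4.

### 2.1. Notation

Since $H_2(M;\mathbb Z_2)=0$, the manifold $M$ is orientable and every connected closed embedded surface separates it. A *domain* is an open set $\Omega$ bounded by such a surface. We write $\Omega^*$ for the other side, $\nu$ for the outer unit normal, and $\mathbf H_\Omega=\operatorname{div}_{\partial\Omega}\nu$ for the mean curvature. For a small function $u$ on $\partial\Omega$, let $\Omega_u$ be the domain bounded by the normal graph of $u$. Domains carry the topology of smooth convergence of their boundaries, with matching sides.

The solutions of $\mathbf H_\Omega=Hh$ are the critical points of
$$E_H(\Omega)=|\partial\Omega|-H\int_\Omega h .$$
For $H>0$, distinct solutions have distinct boundaries, because $\mathbf H_{\Omega^*}=-\mathbf H_\Omega$. At a solution, the linearized operator and the second variation are
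$$J=-\Delta-|A|^2-\mathrm{Ric}(\nu,\nu)-H\,\partial_\nu h,\qquad Q(u)=\int_{\partial\Omega}u\,Ju .$$
The Morse index is the number of negative eigenvalues of $J$. The lowest eigenvalue $\lambda_1$ is simple and has a positive eigenfunction $\varphi$. A minimal surface is *stable* if $\lambda_1\ge0$.

Let $\mathcal M$ be the set of connected closed embedded minimal surfaces of genus at most $\mathfrak g$.

### 2.2. Compactness and min-max

**Theorem 2.1** ([CS], [W1], [Sc]). *A sequence in $\mathcal M$ with bounded area has a subsequence converging as varifolds to $m\Gamma$, with $\Gamma\in\mathcal M$ and $m\in\mathbb N$. If $m=1$, the convergence is smooth. If the surfaces in the sequence are stable, then $m=1$.*

For the last assertion, the curvature estimate of [Sc] makes the convergence locally graphical everywhere. The sheets over the two-sided surface $\Gamma$ are ordered, so connectedness leaves only one.

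A *sweepout* will mean a smooth isotopy of Heegaard surfaces of genus $\mathfrak g$ that degenerates at its two ends to the spines of the two handlebodies, as in [MN].

**Theorem 2.2.**

(a) ([Sm], [CD], [DP], [K].) *For every sweepout $\{\Sigma_t\}$ there is $\Gamma\in\mathcal M$ with $|\Gamma|\le\max_t|\Sigma_t|$.*

(b) ([MN, Theorem 3.4 and its proof].) *Suppose that no surface in $\mathcal M$ is stable, and let $\Gamma\in\mathcal M$. For small $\varepsilon>0$, the normal graphs of $t\varphi$, $|t|\le\varepsilon$, extend to a sweepout in which the other slices have area bounded by a constant less than $|\Gamma|$.*

Part (b) also assumes that $M$ contains no non-orientable embedded surface, which holds here. Set
$$a_0=\inf_{\Gamma\in\mathcal M}|\Gamma|,\qquad \mathcal K=\{\Omega:\ \partial\Omega\in\mathcal M,\ |\partial\Omega|=a_0\}.$$
By Theorem 2.2(a), $\mathcal M$ is non-empty, and $a_0>0$ by the monotonicity formula. If the areas in Theorem 2.1 tend to $a_0$, then $m=1$. Hence $\mathcal K$ is non-empty and compact. It is invariant under $\Omega\mapsto\Omega^*$.

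### 2.3. A mountain pass inequality

**Lemma 2.3.** *Suppose that no surface in $\mathcal M$ is stable, and let $\Omega\in\mathcal K$. Then $\partial\Omega$ has index one. Moreover, let $\psi$ be a smooth function with $Q(\psi)<0$, and let $s>0$ be sufficiently small. Then every continuous path of smooth normal graphs over $\partial\Omega$ from $-s\psi$ to $s\psi$ contains a surface of area at least $a_0$.*

*Proof.* First let $\psi=\varphi$. Suppose that some path from $-s\varphi$ to $s\varphi$ has area less than $a_0$ throughout. Smooth it, and substitute it for the part $|t|\le s$ of the sweepout in Theorem 2.2(b). The resulting sweepout has maximal area less than $a_0$, contrary to Theorem 2.2(a).

If the index were at least two, $Q$ would be negative definite on a plane containing $\varphi$. A small half-circle in this plane would join $-s\varphi$ to $s\varphi$ through surfaces of area less than $a_0$. So the index is one.

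Now let $\psi$ be general. Since $Q\ge0$ on $\varphi^\perp$, we have $\int\psi\varphi\ne0$, and we may assume that this integral is positive. For $\theta\in[0,1]$,
$$Q\big((1-\theta)\psi+\theta\varphi\big)=(1-\theta)^2Q(\psi)+2\theta(1-\theta)\lambda_1\!\int\psi\varphi+\theta^2Q(\varphi)<0 .$$
For small $s$, the segments from $\pm s\psi$ to $\pm s\varphi$ therefore consist of surfaces of area less than $a_0$. The claim follows from the first case. ∎

## 3. The stable case

In this section we prove Theorem 1.4 when $\mathcal M$ contains a stable surface. We begin with a version of a standard foliation lemma (compare [BBN], [So]).

**Lemma 3.1.** *Let $\partial\Omega$ be a stable minimal surface. There are a smooth family $u(t)$, $|t|<\tau$, with $u(0)=0$ and $\partial_tu>0$, and a smooth function $\kappa(t)$ with $\kappa(0)=0$, such that $\Omega_{u(t)}$ has mean curvature $\kappa(t)h$.*

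*Proof.* We solve $\mathbf H_{\Omega_u}=\kappa h$ for $u=t\varphi+w$ with $\int w\varphi=0$. The linearization in $(w,\kappa)$ at the origin is $(w,\kappa)\mapsto Jw-\kappa h$. It is an isomorphism from $(C^{2,\alpha}\cap\varphi^\perp)\times\mathbb R$ to $C^{0,\alpha}$, because $J$ is invertible on $\varphi^\perp$ and $\int h\varphi>0$. The implicit function theorem gives $u(t)$ and $\kappa(t)$.

At $t=0$ we have $J\dot u=\dot\kappa h$, and hence
$$\dot\kappa\int h\varphi=\lambda_1\int\varphi^2 .$$
If $\lambda_1=0$, then $\dot\kappa=0$ and $\dot u=\varphi$. If $\lambda_1>0$, then $J\dot u>0$, and $\dot u>0$ by the maximum principle. In both cases $\partial_tu>0$ after decreasing $\tau$. ∎

**Proposition 3.2.** *Let $\partial\Omega\in\mathcal M$ be stable. For every sufficiently small $H>0$, the open set $\Omega^*$ contains a connected closed embedded surface of genus at most $\mathfrak g$, with mean curvature $Hh$ and index at most one.*

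*Proof.* Consider the domains $\Omega'\supset\Omega$ whose boundary is a stable surface in $\mathcal M$ of area $|\partial\Omega|$. They form a compact set by Theorem 2.1. Choose one of largest volume, call it $\Omega'$, and apply Lemma 3.1 to it.

The function $\kappa$ does not vanish identically on any interval $[0,\tau']$. If it did, the corresponding leaves would be minimal and would all have area $|\partial\Omega|$. Each would carry a positive Jacobi field, namely the normal speed of the foliation, and so would be stable. They would bound domains strictly containing $\Omega'$, contrary to its choice.

We can therefore fix an arbitrarily small $t_1>0$ with $\kappa(t_1)\neq0$. For each $H\in(0,|\kappa(t_1)|)$ there is $t\in(0,t_1)$ with $|\kappa(t)|=H$. The corresponding leaf lies in $\Omega^*$, and one of its two sides has mean curvature $Hh$.

The second eigenvalue of $\partial\Omega'$ is positive. If $t_1$ is small enough, the same holds for this leaf, so its index is at most one. ∎

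Applying the proposition to $\Omega$ and to $\Omega^*$ gives two disjoint solutions. This proves Theorem 1.4 when $\mathcal M$ contains a stable surface.

## 4. A finite-dimensional reduction

We now replace $E_H$, near the whole of $\mathcal K$, by a function on an open subset of a Euclidean space. Only the compactness of $\mathcal K$ and its symmetry are used.

### 4.1. Moments

Given $f_1,\dots,f_k\in C^\infty(M)$, define maps to $\mathbb R^k$ by
$$\mu(\Omega)=\Big(\int_\Omega f_i-\frac12\int_Mf_i\Big)_i,\qquad \ell(u)=\Big(\int_{\partial\Omega}f_iu\Big)_i .$$
Then $\mu(\Omega^*)=-\mu(\Omega)$, and $\ell$ is the derivative of $\mu$ at $\Omega$. For $y\in\mathbb R^k$, the critical points of
$$\Omega\longmapsto E_H(\Omega)+\tfrac12|\mu(\Omega)-y|^2\tag{4.1}$$
are the solutions of
$$\mathbf H_\Omega-Hh+\sum_i\big(\mu_i(\Omega)-y_i\big)f_i=0 .\tag{4.2}$$
Every $\Omega\in\mathcal K$ solves (4.2) with $y=\mu(\Omega)$ and $H=0$.

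**Lemma 4.1.** *The functions $f_i$ can be chosen so that:*

(i) *for every $\Omega\in\mathcal K$, the form $Q(u)+|\ell(u)|^2$ is positive definite;*

(ii) *$\mu$ is injective on $\mathcal K$.*

*Proof.* Fix $\Omega\in\mathcal K$. Take the $L^2$-orthonormal eigenfunctions of $J$ with non-positive eigenvalue, multiply them by a constant $C$ with $C^2>|\lambda_1|$, and extend them smoothly to $M$. With these functions the form in (i) has positive lowest eigenvalue at $\Omega$, and hence at nearby elements of $\mathcal K$. Adding further functions only increases the form. So (i) follows from compactness.

At $\Omega\in\mathcal K$, with $y=\mu(\Omega)$ and $H=0$, the linearization of (4.2) is
$$u\longmapsto Ju+\sum_i\ell_i(u)f_i .\tag{4.3}$$
This operator is Fredholm of index zero from $C^{2,\alpha}$ to $C^{0,\alpha}$, and it is injective by (i). Hence, for $(y,H)$ near $(\mu(\Omega),0)$, equation (4.2) has exactly one solution near $\Omega$.

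Two elements of $\mathcal K$ near $\Omega$ with the same moments solve the same equation, so they coincide. The pairs of distinct elements of $\mathcal K$ with equal moments thus form a compact set. Each such pair is distinguished by the integral of some smooth function, and so are all nearby pairs. Adding finitely many functions gives (ii) and preserves (i). ∎

Fix such functions, with $k\ge2$, and put $Y=\mu(\mathcal K)$. This set is compact and invariant under $y\mapsto-y$. It does not contain $0$, by (ii) applied to $\Omega$ and $\Omega^*$.

### 4.2. The reduced functional

**Proposition 4.2.** *There are an open set $\mathcal U=-\mathcal U$ with $Y\subset\mathcal U\subset\mathbb R^k\setminus\{0\}$, and a smooth family of domains $\Omega(y,H)$, defined for $y\in\mathcal U$ and small $|H|$. Each is a small normal graph over an element of $\mathcal K$, and the function*
$$F_H(y)=E_H\big(\Omega(y,H)\big)+\tfrac12\big|\mu(\Omega(y,H))-y\big|^2$$
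*has the following properties.*

(a) *$\Omega(\mu(\Omega),0)=\Omega$ for $\Omega\in\mathcal K$. The function $F_0$ is even, and $F_0(y)\ge|\partial\Omega(y,0)|$.*

(b) *$\nabla F_H(y)=y-\mu(\Omega(y,H))$. If $y$ is a critical point of $F_H$, then $\Omega(y,H)$ has mean curvature $Hh$. Distinct critical points give distinct domains.*

(c) *At a critical point, the Hessian $\nabla^2F_H$ has the same index as $\partial\Omega(y,H)$. If $\nabla^2F_H(z,z)<0$, then the normal velocity $u_z$ of $\Omega(y+tz,H)$ at $t=0$ satisfies $Q(u_z)<0$.*

*Proof.* Since (4.3) is invertible, the implicit function theorem solves (4.2) uniquely near each $\Omega\in\mathcal K$, with smooth dependence on $(y,H)$. The solutions are smooth by elliptic regularity.

By Lemma 4.1(ii), $\mu$ is a homeomorphism from $\mathcal K$ to $Y$. So for $y$ close to $Y$, all elements of $\mathcal K$ with moments close to $y$ are close to one another. By local uniqueness, the local solutions fit together into a single family $\Omega(y,H)$ on a neighborhood of $Y\times\{0\}$. After shrinking this neighborhood, the form in Lemma 4.1(i) is also positive definite at every $\Omega(y,H)$ with $y$ critical.

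For $H=0$, the left side of (4.2) changes sign under $(\Omega,y)\mapsto(\Omega^*,-y)$. Hence $\Omega(-y,0)=\Omega(y,0)^*$, and (a) follows.

Since $\Omega(y,H)$ is critical for (4.1), only the explicit dependence on $y$ contributes to $\nabla F_H$. This gives the formula in (b). At a critical point we have $\mu(\Omega(y,H))=y$. So (4.2) becomes $\mathbf H_\Omega=Hh$, and the domain determines $y$.

For (c), differentiating (4.2) at a critical point gives
$$Ju_z+\sum_i\big(\ell_i(u_z)-z_i\big)f_i=0 .$$
Thus $u_z$ is the minimizer of the strictly convex function $u\mapsto Q(u)+|\ell(u)-z|^2$. Testing the equation with $u_z$ and using (b), we obtain
$$\nabla^2F_H(z,z)=\langle z-\ell(u_z),z\rangle=Q(u_z)+|\ell(u_z)-z|^2=\min_u\big(Q(u)+|\ell(u)-z|^2\big).$$
If $\nabla^2F_H$ is negative definite on a subspace, then the linear map $z\mapsto u_z$ embeds it into a subspace on which $Q$ is negative definite.

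Conversely, suppose that $Q$ is negative definite on a subspace. Then $\ell$ is injective there by Lemma 4.1(i), and $\nabla^2F_H(\ell(u),\ell(u))\le Q(u)<0$ for $u\ne0$ in it. The two indices therefore agree. ∎

## 5. The unstable case

Throughout this section no surface in $\mathcal M$ is stable. We show that $F_H$ has two critical points for small $H$.

### 5.1. Removing the unstable direction

By Lemma 2.3 and Proposition 4.2(c), $\nabla^2F_0$ has exactly one negative eigenvalue at each point of $Y$. Near $Y$ its lowest eigenvalue is therefore simple, and the corresponding eigenlines form a smooth line field $\mathbf e$. Since $F_0$ is even, $\mathbf e$ is invariant under $y\mapsto-y$.

Let $c_y(s)$ be a unit speed integral curve of $\mathbf e$ with $c_y(0)=y$. Its orientation will not matter. For $y\in Y$ we have $(F_0\circ c_y)''(0)<0$. By compactness there are $s_0,\gamma>0$ such that
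$$(F_H\circ c_y)''(s)\le-\gamma\tag{5.1}$$
whenever $y$ is near $Y$, $|s|\le s_0$ and $|H|$ is small. It follows that, in a small symmetric neighborhood of $Y$,
$$\mathcal N=\{y:\ \nabla F_0(y)\perp\mathbf e(y)\}$$
is a smooth hypersurface. It contains $Y$, is transverse to $\mathbf e$, and satisfies $\mathcal N=-\mathcal N$. For $y\in\mathcal N$, the function $F_0\circ c_y$ attains its maximum on $[-s_0,s_0]$ at $s=0$.

**Lemma 5.1.** *On a neighborhood of $Y$ in $\mathcal N$ we have $F_0\ge a_0$, with equality exactly on $Y$.*

*Proof.* Suppose that $y_n\in\mathcal N$ converge to $y_0\in Y$ and that $F_0(y_n)<a_0$. Put $\Omega=\Omega(y_0,0)$, and orient the curves so that $c_{y_n}\to c_{y_0}$. For small $|s|$ and large $n$, write
$$\Omega(c_{y_n}(s),0)=\Omega_{u_n(s)},\qquad \Omega(c_{y_0}(s),0)=\Omega_{u_0(s)} .$$
By Proposition 4.2(c), $u_0(s)=s\psi+O(s^2)$ in $C^2$, with $Q(\psi)<0$.

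Along the segment from $s\psi$ to $u_0(s)$, the area is $a_0+\frac12s^2Q(\psi)+O(|s|^3)$. Fix $s_1>0$ so small that this is less than $a_0$ for $s=\pm s_1$, and that Lemma 2.3 applies with $s=s_1$. For large $n$, the segments from $u_0(\pm s_1)$ to $u_n(\pm s_1)$ also have area less than $a_0$. Finally, for $|s|\le s_1$,
$$|\partial\Omega_{u_n(s)}|\le F_0(c_{y_n}(s))\le F_0(y_n)<a_0 .$$
These five pieces form a path from $-s_1\psi$ to $s_1\psi$ with area less than $a_0$ throughout, contrary to Lemma 2.3. Hence $F_0\ge a_0$ on $\mathcal N$ near $Y$.

If equality holds at such a point $y$, then $y$ is a local minimum of $F_0|_{\mathcal N}$. Since $\nabla F_0(y)\perp\mathbf e(y)$ and $\mathbf e$ is transverse to $\mathcal N$, the point $y$ is critical for $F_0$. By Proposition 4.2(b), $\Omega(y,0)$ then belongs to $\mathcal K$ and has moments $y$. So $y\in Y$. ∎

### 5.2. Two critical points

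Choose a compact symmetric neighborhood $U$ of $Y$ in $\mathcal N$ on which Lemma 5.1 holds. The minimum of $F_0$ on the frontier of $U$ exceeds $a_0$. By Sard's theorem, $F_0|_{\mathcal N}$ has a regular value $b$ strictly between the two. Then
$$B=\{y\in U:\ F_0(y)\le b\}$$
is a non-empty compact manifold with boundary. The gradient of $F_0|_{\mathcal N}$ points strictly outward along $\partial B$, and $y\mapsto-y$ maps $B$ to itself without fixed points.

For $y\in B$ and small $|H|$, inequality (5.1) shows that $F_H$ has a unique maximum point $p_H(y)$ on $c_y([-s_0,s_0])$, and that this point is interior. By the implicit function theorem it depends smoothly on $(y,H)$, and $p_0(y)=y$. Hence, for small $|H|$, the map $p_H$ is an embedding of $B$ transverse to $\mathbf e$, and $\nabla F_H\perp\mathbf e$ along its image. Set
$$G_H=F_H\circ p_H:B\to\mathbb R .$$
Then $p_H$ maps the critical points of $G_H$ injectively to critical points of $F_H$.

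**Proposition 5.2.** *For small $|H|$, the function $G_H$ has at least two critical points in the interior of $B$, one of which is a minimum.*

*Proof.* As $H\to0$, $G_H$ converges to $F_0|_B$ in $C^1$. So its gradient points strictly outward along $\partial B$. The minimum is therefore attained at an interior point $y_*$, and the negative gradient flow maps $B$ into itself for all positive times.

Suppose that $y_*$ is the only critical point. Then it is the only minimum point. So for small $\eta>0$, the set $\{G_H\le G_H(y_*)+\eta\}$ lies in a coordinate ball in the interior of $B$. Outside this set, $|\nabla G_H|$ is bounded below by a positive constant. The flow therefore carries all of $B$ into the coordinate ball in finite time.

It follows that the identity of $B$ is homotopic to a constant map. By the Lefschetz fixed point theorem, $y\mapsto-y$ has a fixed point in $B$. This is impossible, since $0\notin B$. ∎

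### Proof of Theorem 1.4

If $\mathcal M$ contains a stable surface, the theorem was proved in Section 3. Otherwise, Propositions 5.2 and 4.2(b) give two distinct domains with mean curvature $Hh$ for every small $H>0$. Their boundaries are distinct, because $Hh>0$. They are normal graphs over surfaces in $\mathcal M$, so they are connected and embedded, and have genus at most $\mathfrak g$.

At the critical point $p_H(y_*)$, the Hessian of $F_H$ is non-negative on the tangent space of the hypersurface $p_H(B)$. Its index is thus at most one. By Proposition 4.2(c), so is the index of the corresponding surface. ∎

### Proof of Corollary 1.2

Pacard and Xu [PX] showed that, for every sufficiently large $H$, there is a smooth function on the ambient manifold whose critical points give distinct embedded spheres of constant mean curvature $H$. Such a function has at least two critical points. Theorem 1.1 covers small $H$. ∎

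## 6. Optimality of the count

In this section $g_0$ is the unit round metric on $S^3\subset\mathbb R^4=\mathbb C^2$, and $h\equiv1$. For $v\in S^3$, let $D_v=\{x\in S^3:\ x\cdot v>0\}$. We use the following result.

**Theorem 6.1** ([AMN, Theorem A]). *Let $\rho$ be a smooth odd function on $S^3$. There is a smooth family of functions $\rho_t$, defined for small $|t|$, with $\rho_0=0$ and $\partial_t\rho_t|_{t=0}=\rho$, that has the following property. The metric $g_t=e^{2\rho_t}g_0$ carries a smooth family of embedded minimal spheres, parametrized by $\mathbb{RP}^3$, which converges smoothly to the family of great spheres as $t\to0$.*

### 6.1. The choice of $\rho$

**Lemma 6.2.** *There is a smooth odd function $\rho$ on $S^3$ such that*
$$f(v)=\int_{D_v}(\Delta\rho+3\rho)$$
*is a Morse function with exactly two critical points.*

*Proof.* Put
$$f(z_1,z_2)=\operatorname{Re}\big(e^{2\pi i|z_1|^4}z_1\big).$$
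This is the linear function $\operatorname{Re}z_1$ composed with the odd diffeomorphism $(z_1,z_2)\mapsto(e^{2\pi i|z_1|^4}z_1,z_2)$. So $f$ is an odd Morse function with two critical points.

The function $f$ is $L^2$-orthogonal to all linear functions. For those depending only on $z_2$, average over the argument of $z_2$. For those depending only on $z_1$, average over the argument of $z_1$, and use that $s=|z_1|^2$ is uniformly distributed on $[0,1]$ and $\int_0^1se^{2\pi is^2}ds=0$. Hence $f$ is a sum of spherical harmonics of odd degree $j\ge3$.

For a spherical harmonic $P$ of odd degree $j$, the Funk–Hecke formula gives
$$\int_{D_v}P=\Big(\frac{4\pi}{j+1}\int_0^{\pi/2}\sin\big((j+1)\theta\big)\sin\theta\,d\theta\Big)P(v)=\frac{(-1)^{(j-1)/2}\,4\pi}{j(j+2)}\,P(v).$$
The operator $\rho\mapsto\int_{D_v}(\Delta+3)\rho$ therefore acts in degree $j$ as multiplication by
$$\pm4\pi\Big(1-\frac{3}{j(j+2)}\Big).$$
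For $j\ge3$ these numbers are bounded away from zero. Dividing the harmonic components of $f$ by them gives a smooth odd $\rho$. ∎

Let $g_t$ be the metrics given by Theorem 6.1 for this $\rho$.

### 6.2. Spheres near the equators

**Lemma 6.3.** *If $|t|$ and $H$ are small, every embedded sphere in $(S^3,g_t)$ with constant mean curvature $H$ and area at most $5\pi$ is smoothly close to a great sphere.*

*Proof.* Take a sequence of such spheres with $t,H\to0$. By Allard's compactness theorem [A] and the monotonicity formula, a subsequence converges to a non-zero stationary integral varifold in $(S^3,g_0)$ of mass at most $5\pi$. Monotonicity for the cone over this varifold bounds its density by $5/4$.

A two-dimensional stationary integral cone in $\mathbb R^3$ with density less than $3/2$ is a plane of multiplicity one. By Allard's regularity theorem, the limit is a smooth surface and the convergence is smooth. The limit is then a minimal sphere, and hence a great sphere [Al]. ∎

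The hemispheres form a non-degenerate critical manifold of the area of $g_0$: the Jacobi fields of $\partial D_v$ are the restrictions of linear functions. We can therefore apply the usual Lyapunov–Schmidt reduction (see [W2]).

Every domain near a hemisphere can be written uniquely as $(D_v)_u$, with $u$ small and orthogonal to the linear functions on $\partial D_v$. For small $t$ and $H$ there is a unique such $u=u(v,t,H)$ at which the functional $E_H$ of $g_t$ is critical with respect to $u$. It depends smoothly on $(v,t,H)$. Write $\Omega_{v,t,H}$ for the resulting domain, and set
$$\Phi_{t,H}(v)=E_H(\Omega_{v,t,H}).$$
The domains near hemispheres with constant mean curvature $H$ correspond bijectively to the critical points of $\Phi_{t,H}$ on $S^3$.

### Proof of Theorem 1.3

The minimal spheres of Theorem 6.1, taken with both sides, give a continuous map from $S^3$ into the critical set of $\Phi_{t,0}$. This map is close to the identity, so it has degree one and is onto. Hence $\Phi_{t,0}$ is constant, and $\partial\Omega_{v,t,0}$ is minimal for every $v$.

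Since $u(v,t,H)$ is a critical point with respect to $u$, we have
$$\partial_H\Phi_{t,H}(v)\big|_{H=0}=-V_t(v),\qquad V_t(v):=\operatorname{Vol}_{g_t}(\Omega_{v,t,0}).$$

We compute $V_t$ to first order in $t$. Let $\dot u=\partial_tu(v,0,0)$. The mean curvature in $g_t$ is $e^{-\rho_t}(\mathbf H+2\partial_\nu\rho_t)$, where $\mathbf H$ and $\nu$ refer to $g_0$. Differentiating the minimal surface equation gives
$$(\Delta_{\partial D_v}+2)\dot u=2\,\partial_\nu\rho .$$
Integrating over $\partial D_v$ and applying the divergence theorem, we find $\int_{\partial D_v}\dot u=\int_{D_v}\Delta\rho$. Therefore
$$\partial_tV_t(v)\big|_{t=0}=3\int_{D_v}\rho+\int_{\partial D_v}\dot u=f(v).$$
As $V_0$ is constant, $(V_t-V_0)/t$ converges to $f$ in $C^2$. By Lemma 6.2, $V_t$ is a Morse function with exactly two critical points for every small $t\neq0$.

Fix such a $t$. As $H\to0$,
$$\frac{\Phi_{t,H}-\Phi_{t,0}}{H}\longrightarrow-V_t\quad\text{in }C^2(S^3).$$
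Since $\Phi_{t,0}$ is constant, $\Phi_{t,H}$ has exactly two critical points for all small $H>0$. They give two distinct embedded spheres with constant mean curvature $H$ and area close to $4\pi$. By Lemma 6.3 there are no others of area at most $5\pi$. Since $t$ can be taken arbitrarily small, the theorem follows. ∎

## References

[AR] U. Abresch and H. Rosenberg, *Generalized Hopf differentials*, Mat. Contemp. 28 (2005).

[A] W. K. Allard, *On the first variation of a varifold*, Ann. of Math. 95 (1972).

[Al] F. J. Almgren, *Some interior regularity theorems for minimal surfaces and an extension of Bernstein's theorem*, Ann. of Math. 84 (1966).

[AMN] L. Ambrozio, F. C. Marques and A. Neves, *Riemannian metrics on the sphere with Zoll families of minimal hypersurfaces*, arXiv:2112.01448.

[BBN] H. Bray, S. Brendle and A. Neves, *Rigidity of area-minimizing two-spheres in three-manifolds*, Comm. Anal. Geom. 18 (2010).

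[CZ] D. R. Cheng and X. Zhou, *Existence of constant mean curvature 2-spheres in Riemannian 3-spheres*, Comm. Pure Appl. Math. 76 (2023).

[CS] H. I. Choi and R. Schoen, *The space of minimal embeddings of a surface into a three-dimensional manifold of positive Ricci curvature*, Invent. Math. 81 (1985).

[CD] T. H. Colding and C. De Lellis, *The min-max construction of minimal surfaces*, Surv. Differ. Geom. 8 (2003).

[DP] C. De Lellis and F. Pellandini, *Genus bounds for minimal surfaces arising from min-max constructions*, J. Reine Angew. Math. 644 (2010).

[D] A. Dey, *Existence of multiple closed CMC hypersurfaces with small mean curvature*, J. Differential Geom. 125 (2023).

[GL] F. Gaia and X. Li, *Existence of constant mean curvature surfaces with controlled topology in 3-manifolds*, arXiv:2602.16635.

[K] D. Ketover, *Genus bounds for min-max minimal surfaces*, J. Differential Geom. 112 (2019).

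[MN] F. C. Marques and A. Neves, *Rigidity of min-max minimal spheres in three-manifolds*, Duke Math. J. 161 (2012).

[MZ] L. Mazurowski and X. Zhou, *Pairs of embedded spheres with pinched prescribed mean curvature*, arXiv:2511.08228.

[PX] F. Pacard and X. Xu, *Constant mean curvature spheres in Riemannian manifolds*, Manuscripta Math. 128 (2009).

[RS] H. Rosenberg and G. Smith, *Degree theory of immersed hypersurfaces*, Mem. Amer. Math. Soc. 265 (2020).

[SS] L. Sarnataro and D. Stryker, *Optimal regularity for minimizers of the prescribed mean curvature functional over isotopies*, arXiv:2304.02722.

[Sc] R. Schoen, *Estimates for stable minimal surfaces in three-dimensional manifolds*, Ann. of Math. Stud. 103 (1983).

[Sm] F. Smith, *On the existence of embedded minimal 2-spheres in the 3-sphere, endowed with an arbitrary Riemannian metric*, Ph.D. thesis, University of Melbourne, 1982.

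[So] A. Song, *Existence of infinitely many minimal hypersurfaces in closed manifolds*, Ann. of Math. 197 (2023).

[T] F. Torralbo, *Rotationally invariant constant mean curvature surfaces in homogeneous 3-manifolds*, Differential Geom. Appl. 28 (2010).

[WZ1] Z. Wang and X. Zhou, *Existence of four minimal spheres in $S^3$ with a bumpy metric*, arXiv:2305.08755.

[WZ2] Z. Wang and X. Zhou, *Existence of two embedded minimal spheres in $S^3$ with an arbitrary metric*, arXiv:2607.08631.

[W1] B. White, *Curvature estimates and compactness theorems in 3-manifolds for surfaces that are stationary for parametric elliptic functionals*, Invent. Math. 88 (1987).

[W2] B. White, *The space of minimal submanifolds for varying Riemannian metrics*, Indiana Univ. Math. J. 40 (1991).

[Y] R. Ye, *Foliation by constant mean curvature spheres*, Pacific J. Math. 147 (1991).

[Z] X. Zhou, *Mean curvature and variational theory*, Proceedings of the International Congress of Mathematicians, 2022.

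[ZZ] X. Zhou and J. J. Zhu, *Min-max theory for constant mean curvature hypersurfaces*, Invent. Math. 218 (2019).
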